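\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\Om}{\mathcal O_{\min}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Irreducible restrictions in infinite dimensions]{Irreducible restrictions of infinite-dimensional representations to reductive subgroups}
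\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple Lie group, let $H$ be a proper reductive subgroup and let $\pi$ be an infinite-dimensional irreducible unitary representation of $G$. We determine when $\pi|_H$ is irreducible, and when it is a finite sum of irreducible representations. The first question is answered for arbitrary infinite-dimensional simple modules over a complex simple Lie algebra, which extends a theorem of Dynkin. The second is also answered for $p$-adic groups.
\end{abstract}

\maketitle

\section{Introduction}

An irreducible representation of a simple group seldom remains irreducible on a proper reductive subgroup. For finite-dimensional representations of complex groups, the exceptions were listed by Dynkin \cite{Dyn}. Seitz \cite{Sei} and Testerman \cite{Tes} studied connected subgroups in positive characteristic. Disconnected subgroups of classical groups were taken up by Ford \cite{For}, and by Burness, Ghandour and Testerman \cite{BGT}, who settled the case of geometric maximal subgroups of positive dimension.

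For infinite-dimensional unitary representations the problem is discussed by Kobayashi in \cite[Section 3]{Ko2}. He calls $\pi|_H$ \emph{almost irreducible} if it is a finite direct sum of irreducible representations, and considers for which triples $(G,H,\pi)$ the restriction is irreducible or almost irreducible. He gives three families of examples: certain Zuckerman modules $A_{\mathfrak q}(\lambda)$, certain degenerate principal series, and the minimal representations of $\mathrm O(p,q)$. He also observes that, by work of Dunne and Zierau, his list contains every irreducible restriction of an $A_{\mathfrak q}(\lambda)$ with $\lambda$ sufficiently positive. Other examples come from the Joseph ideal; see Levasseur and Smith \cite{LS} and McGovern \cite{McG}. To our knowledge there has been no classification for general $\pi$.

The geometry behind these examples is better understood. Brylinski and Kostant \cite{BK} studied pairs of Lie algebras that share a nilpotent orbit, and Panyushev \cite{Pan} completed their list and found all the orbits concerned. We show that this list decides almost irreducibility. We then determine the much smaller class of representations whose restriction is irreducible.

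We work in the following two settings.
\begin{itemize}
\item[(R)] $G$ is a connected Lie group with finite centre whose complexified Lie algebra $\g$ is simple, $H$ is a closed subgroup with finitely many components and complexified Lie algebra $\h$, and $\pi$ is an irreducible unitary representation of $G$.
\item[(P)] $F$ is a finite extension of $\mathbb Q_p$, $G$ and $H$ are the groups of $F$-points of a connected absolutely almost simple group and a connected reductive $F$-subgroup, and $\pi$ is an irreducible smooth complex representation of $G$. Here $\g$ and $\h$ are obtained from the Lie algebras by means of an embedding $F\to\C$.
\end{itemize}
Throughout, $\pi$ is infinite-dimensional and $\h$ is a proper subalgebra that is reductive in $\g$. Some non-zero nilpotent orbits of $\g$ are attached to $\pi$, and we call them the \emph{orbits of $\pi$}. In setting (R) there is just one, the dense orbit in the associated variety of the annihilator of $\pi$. In setting (P) they are the non-zero orbits that meet the wave front set of $\pi$ (see Section \ref{s:padic}).

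\begin{theorem}\label{t:1}
In settings {\rm (R)} and {\rm (P)}, the restriction $\pi|_H$ has finite length if and only if $(\g,\h,\OO)$ appears in Table \ref{tab:1} for each orbit $\OO$ of $\pi$.
\end{theorem}

Let $\Gamma$ be the group of automorphisms of $\g$ that fix $\h$ pointwise. For a $\g$-module $M$, write $M^\gamma$ for its twist by $\gamma$ and set $\Gamma_M=\{\gamma\in\Gamma\mid M^\gamma\cong M\}$. We say that $M$ is \emph{exceptional} if $(\g,\h)=(\so_7,G_2)$, the ideal $\Ann M$ appears in Table \ref{tab:2}, and $M$ has infinitesimal character $(\frac32,\frac12,\frac12)$.

\begin{theorem}\label{t:2}
Let $\g$ be a complex simple Lie algebra, let $\h$ be a proper subalgebra that is reductive in $\g$, and let $M$ be any infinite-dimensional simple $\g$-module.
\begin{itemize}
\item[{\rm (a)}] Suppose that $M$ is not exceptional. Then $M|_\h$ is simple if and only if $(\g,\h,\Ann M)$ appears in Table \ref{tab:2} and $\Gamma_M=1$.
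\item[{\rm (b)}] Suppose that $M$ is exceptional. Then $M$ embeds in a simple $\so_8$-module $\widetilde M$ annihilated by the Joseph ideal. Moreover, $M|_\h$ is simple if and only if the stabilizer of $\widetilde M$ in the triality group $S_3$ centralizes $\so_7$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:3}
In setting {\rm (R)}, the restriction $\pi|_H$ is reducible unless $(\g,\h)$ appears in Table \ref{tab:1}. Suppose that it does. Choose a maximal compact subgroup $K$ of $G$ containing one of $H^0$, and let $M$ be the $\g$-module of $K$-finite vectors in $\pi$.
\begin{itemize}
\item[{\rm (a)}] If $H$ is connected, then $\pi|_H$ is irreducible if and only if $M$ satisfies the conditions of Theorem \ref{t:2}.
\item[{\rm (b)}] In general, $\pi|_H$ is irreducible if and only if $\Ann M$ appears in Table \ref{tab:2} and $H$ fixes only the scalars in $\End_{H^0}(\pi)$. For such an annihilator, $\End_{H^0}(\pi)$ is the algebra $\End_\h(M)$ computed in Proposition \ref{p:branch}.
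\end{itemize}
\end{theorem}

\begin{remark}
The statements call for a few comments.
\begin{itemize}
\item[(a)] Triples are listed up to automorphisms of $\g$. We write $\Om$ for the minimal orbit, and a condition on $x\in\OO$ refers to the natural module $W$. In case (vi), $W|_\h$ is the sum of a spin module and a line. The pairs $(\so_6,\so_5)$ and $(\so_5,\so_4)$ fall under (ii) and (iii).
\item[(b)] In Table \ref{tab:2}, $L(\lambda)$ is the simple module of highest weight $\lambda=\sum x_i\e_i$, and $s\in\C$ is arbitrary. In case (i) we put $x_{n+1}=0$ if $N=2n+1$. In case (ii), $\lambda$ is taken modulo $(1,\dots,1)$ and $s$ may occupy any position.
\item[(c)] Table \ref{tab:2} reflects some of the modular examples. For $N$ odd and $x_n=\frac12$, the equations in case (i) become, modulo a prime, Ford's congruences for $D_n.2<B_n$ \cite[Remark 1(d)]{BGT}. The congruence $2a+3\equiv0$ in \cite[Remark 1(e)]{BGT} corresponds to the odd oscillator module in case (iii).
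\item[(d)] There are no examples when $\g$ has type $A_1$, $A_{2n}$, $E_7$ or $E_8$.
\item[(e)] Complex simple groups, regarded as real groups, are treated in Proposition \ref{p:complex}. In setting (P) we decide finite length only, not irreducibility.
\end{itemize}
\end{remark}

\renewcommand{\arraystretch}{1.2}
\begin{table}[ht]
$$\begin{array}{llllll}\hline
 & \g & \h & \OO & \Gamma & \mbox{Conditions}\\ \hline
{\rm (i)} & \so_N & \so_{N-1} & x^2=0 & \Z/2 & N\ge7\\
{\rm (ii)} & \sll_{2n} & \spp_{2n} & \Om & \Z/2 & n\ge2\\
{\rm (iii)} & \spp_{2n} & \spp_{2n_1}\oplus\dots\oplus\spp_{2n_r} & \Om & (\Z/2)^{r-1} & \sum n_i=n,\ r\ge2\\
{\rm (iv)} & \so_7 & G_2 & \operatorname{rank}x=2 & 1 & \\
{\rm (v)} & \so_8 & G_2 & \Om & S_3 & \\
{\rm (vi)} & \so_9 & \mathfrak{spin}_7 & \Om & \Z/2 & \\
{\rm (vii)} & G_2 & A_2 & \Om & \Z/3 & \\
{\rm (viii)} & F_4 & B_4 & \Om & \Z/2 & \\
{\rm (ix)} & F_4 & D_4 & \Om & (\Z/2)^2 & \\
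{\rm (x)} & E_6 & F_4 & \Om & \Z/2 & \\ \hline
\end{array}$$
\caption{The restrictions of finite length}\label{tab:1}
\end{table}

\begin{table}[ht]
$$\begin{array}{lll}\hline
\mbox{Case} & \Ann M & \mbox{Conditions}\\ \hline
{\rm (i)} & \Ann L(\lambda) & (x_i-x_{i+1})(x_i+x_{i+1}+\frac N2-i-1)=0 \mbox{ for } 1\le i<\frac N2\\
{\rm (ii)} & \Ann L(\lambda) & \lambda=(-1,\dots,-1,s,0,\dots,0)\\
{\rm (iv)} & \Ann L(\lambda) & \lambda=(s,0,0),\ (-1,s,0)\mbox{ or }(-1,-1,s)\\
\mbox{(iii), (v)--(x)} & \mbox{Joseph ideal} & \\ \hline
\end{array}$$
\caption{The annihilators in Theorems \ref{t:2} and \ref{t:3}}\label{tab:2}
\end{table}
\renewcommand{\arraystretch}{1}

Our strategy has a parallel in \cite{BGT}. There, Clifford theory shows that the highest weights of the $H^0$-composition factors are conjugate. An $H$-invariant function of weights therefore takes one value on all of them, and most modules are eliminated by finding a maximal vector on which it takes another. Our analogue of the linear functions used in \cite{BGT} is the Casimir element of $\h$. This makes sense on a module that has no weights, and whether it acts as a scalar depends only on the annihilator. We can thus test it where weights are available: on a maximal vector for $\h$ in the associated variety, and at the top of a highest weight module with the same annihilator. Sufficiency is then proved by Clifford theory for the finite group $\Gamma$. The use of associated varieties in branching problems goes back to Kobayashi \cite{Ko1}, and the role of $U(\g)^\h$ has been developed by Kitagawa \cite{Kit}.

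The paper is arranged as follows. Section \ref{s:prel} collects the background. We find the possible orbits in Section \ref{s:orbit}, the possible annihilators in Section \ref{s:ann}, and the branching laws in Section \ref{s:branch}; together these give Theorem \ref{t:2}. Theorem \ref{t:3} and the real case of Theorem \ref{t:1} are proved in Section \ref{s:real}, and the $p$-adic case in Section \ref{s:padic}.

\section{Preliminaries}\label{s:prel}

\subsection{Notation}

Let $\kappa$ be the Killing form of $\g$. We use it to identify $S(\g)$ with $\C[\g]$, and we embed $S^2\g$ in $U(\g)$ by symmetrization. If $\h$ is semisimple, then $\g=\h\oplus\m$ with $\m=\h^\perp$, and we write $\varphi:\g\to\h$ for the projection. The quadratic form
$$q(x)=\kappa(\varphi(x),\varphi(x))$$
lies in $S^2\h$, and its image $C\in U(\h)$ is the Casimir element of $\h$ relative to $\kappa$. It is fixed by every automorphism of $\g$ that normalizes $\h$.

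Fix a Borel subalgebra and a Cartan subalgebra of $\g$, with the usual coordinates $\e_i$ in the classical types. Let $\theta$ be the highest root and let $v^+$ be a maximal vector of $L(\lambda)$.

\subsection{Primitive ideals}

Let $M$ be a simple $\g$-module and put $I=\Ann M$. We use the following standard facts.
\begin{itemize}
\item A simple module for a $\C$-algebra of countable dimension has only scalar endomorphisms.
\item $I=\Ann L(\lambda)$ for some $\lambda$ \cite{Duf}.
\item The zero set of $\gr I$ is the closure of a nilpotent orbit $\OO$ \cite{Jo2}, and $\OO=0$ precisely when $\dim M<\infty$.
\item The prime ideal of $\Ob_{\min}$ is generated by the invariant complement of $L(2\theta)$ in $S^2\g$ (Kostant; see \cite{GS}).
\item If $\g$ is not of type $A$, there is a unique two-sided ideal $J$ of $U(\g)$ such that $\gr J$ is this prime ideal. This is the \emph{Joseph ideal}. It is maximal, and $U(\g)/J\cong\bigoplus_{k\ge0}L(k\theta)$ under the adjoint action \cite{Jo1,GS}.
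\end{itemize}

\begin{lem}\label{l:zero}
Let $E\subset U(\g)$ be a finite-dimensional $\ad\g$-submodule, with zero weight space $E_0$. Then $E$ annihilates $L(\lambda)$ if and only if $E_0v^+=0$.
\end{lem}

\begin{proof}
Since $EU(\g)=U(\g)E$, the space $E$ annihilates $L(\lambda)$ if $Ev^+=0$. Otherwise $Ev^+$ is a non-zero finite-dimensional module for the Borel subalgebra. It therefore contains a maximal vector, which is a multiple of $v^+$, and so $E_0v^+\ne0$.
\end{proof}

\subsection{Clifford theory}

Let a finite group $\Gamma$ act on a $\C$-algebra $R$ of countable dimension, and let $M$ be a simple $R$-module. For $\gamma\in\Gamma_M$ there is an operator $T_\gamma\in\mathrm{GL}(M)$, unique up to a scalar, with $T_\gamma r=\gamma(r)T_\gamma$ for all $r\in R$. We need the following standard form of Clifford's theorem.

\begin{lem}\label{l:cliff}
The $R^\Gamma$-module $M$ is semisimple of finite length, and $\End_{R^\Gamma}(M)$ is the span $\mathcal E$ of the operators $T_\gamma$ with $\gamma\in\Gamma_M$.
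\end{lem}

\begin{proof}
The algebra $\mathcal E$ is a quotient of a twisted group algebra, so it is semisimple. Write $M=\bigoplus_\rho\rho\otimes M_\rho$, where $\rho$ runs over its simple modules. It is enough to show that $R^\Gamma$ acts densely in $\End_{\mathcal E}(M)=\prod_\rho\End(M_\rho)$.

Let $f\in\End_{\mathcal E}(M)$ and let $V\subset M$ be finite-dimensional and $\mathcal E$-stable. Choose representatives $\gamma_1=1,\gamma_2,\dots,\gamma_k$ for the cosets $\Gamma_M\gamma$. The modules $M^{\gamma_i}$ are pairwise non-isomorphic. By the density theorem, some $r\in R$ agrees with $f$ on $V$ and satisfies $\gamma_i(r)V=0$ for $i>1$. The invariant $\sum_{\gamma}\gamma(r)$ acts as $\sum_{\delta\in\Gamma_M}\sum_iT_\delta\gamma_i(r)T_\delta^{-1}$, which agrees with $|\Gamma_M|f$ on $V$.
\end{proof}

\begin{lem}\label{l:simple}
Let $A=U(\g)/J$ and let $\Sigma$ be a finite group of automorphisms of $\g$. Then $A\rtimes\Sigma$ and $A^\Sigma$ are simple rings.
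\end{lem}

\begin{proof}
By uniqueness, $\Sigma$ preserves $J$. Since $\gr A$ is a domain, the units of $A$ are scalars, so each non-trivial element of $\Sigma$ is an outer automorphism of the simple ring $A$. For such an action in characteristic zero, the skew group ring and the fixed ring are simple \cite[Chapter 2]{Mon}.
\end{proof}

\subsection{Shared orbits}

The next result is due to Panyushev \cite[Sections 3--5]{Pan}, following Brylinski and Kostant \cite{BK}.

\begin{thm}\label{t:pan}
Let $\h$ be a proper semisimple subalgebra of $\g$ and let $\OO$ be a non-zero nilpotent orbit. Then $\Ob\cap\m=0$ if and only if $(\g,\h,\OO)$ appears in Table \ref{tab:1}. In that case the connected group with Lie algebra $\h$ has a dense orbit in $\OO$, and $\varphi$ is a finite map from $\Ob$ onto the closure of a nilpotent orbit $\OO'$ of $\h$.
\end{thm}

\begin{rmk}\label{r:degree}
In cases (v)--(x) the map $\Ob\to\overline{\OO'}$ has degree $|\Gamma|$. Indeed, the degree is at least $|\Gamma|$, because $\Gamma$ acts faithfully on $\OO$ and preserves the fibres. It is at most $|\pi_1(\OO')|$, because the dense orbit covers $\OO'$. Now $\OO'$ is determined by its dimension: in the six cases it is $G_2(a_1)$, $(3,2^2)$, $(3)$, $(2^4,1)$, $(3,2^2,1)$ and $\widetilde A_1$. The fundamental groups have orders $6,2,3,2,4,2$ (see \cite[Sections 6.1 and 8.4]{CM}).
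\end{rmk}

\section{The associated variety}\label{s:orbit}

In this section and the next two, $M$ is an infinite-dimensional simple $\g$-module, $I=\Ann M$, $A=U(\g)/I$, and $\Ob$ is the zero set of $\gr I$.

\subsection{The main result}

\begin{prop}\label{p:orbit}
The centralizer $A^\h$ is finite-dimensional if and only if $(\g,\h,\OO)$ appears in Table \ref{tab:1}. When this holds, $A$ is finitely generated as a left and as a right $U(\h)$-module.
\end{prop}

\subsection{Proof of Proposition \ref{p:orbit}}

\begin{lem}\label{l:key}
Let $\h$ be semisimple and let $\OO$ be any non-zero nilpotent orbit. Then $\Ob\cap\m=0$ if and only if $\g^\h=0$ and $q$ vanishes on $\OO$.
\end{lem}

\begin{proof}
If $\Ob\cap\m=0$, then $\C[\Ob]^\h=\C$ by Theorem \ref{t:pan}. So $q$ vanishes on $\OO$, and $\g^\h=0$ because $\OO$ spans $\g$.

For the converse, suppose that the closed cone $\Ob\cap\m$ is non-zero. By Borel's fixed point theorem it contains a maximal vector $x$ for $\h$. Let $\beta$ be the weight of $x$ for the corresponding Cartan subalgebra $\mathfrak t$ of $\h$. Then $\beta\ne0$, since $\g^\h=0$. Choose $y\in\g$ of weight $-\beta$ with $\kappa(x,y)=1$. The element $\varphi([x,y])$ has weight zero, so it lies in $\mathfrak t$, and
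$$\kappa(\xi,\varphi([x,y]))=\kappa([\xi,x],y)=\beta(\xi)\qquad(\xi\in\mathfrak t).$$
Thus $\varphi([x,y])$ is dual to $\beta$. As $\kappa$ is positive definite on the real span of the coroots of $\h$, we get $q([x,y])>0$. Since $\varphi(x)=0$, it follows that
$$q(e^{s\ad y}x)=s^2q([x,y])+O(s^3)$$
is non-zero for small $s\ne0$. But $e^{s\ad y}x\in\Ob$, so $q$ does not vanish on $\OO$.
\end{proof}

\begin{rmk}
If a reductive subgroup has a dense orbit in $\OO$, then $\C[\Ob]^\h=\C$, and Lemma \ref{l:key} gives $\Ob\cap\m=0$. This implication was proved for $\Om$ and left open in general in \cite[Section 3.2]{Pan}.
\end{rmk}

\begin{proof}[Proof of Proposition \ref{p:orbit}]
The adjoint action of $\h$ on $A$ is semisimple. Hence $\dim A^\h=\dim(\gr A)^\h$, and $(\gr A)^\h$ maps onto $\C[\Ob]^\h$. If $\dim A^\h<\infty$, then the domain $\C[\Ob]^\h$ equals $\C$. In degree one this says that $\g^\h=0$, so $\h$ is semisimple. In degree two it says that $q$ vanishes on $\OO$. Now apply Lemma \ref{l:key} and Theorem \ref{t:pan}.

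Conversely, suppose that the triple is listed. The algebra $(\gr A)^\h$ is finitely generated. Its homogeneous elements of positive degree vanish on $\Ob$ and so are nilpotent, whence it has finite dimension. The quotient $\gr A/\h\gr A$ is supported on $\Ob\cap\m=0$, so it too has finite dimension. Thus $\gr A$ is finite over $S(\h)$, which gives the last assertion.
\end{proof}

\section{The annihilator}\label{s:ann}

\subsection{The main result}

\begin{prop}\label{p:ann}
Let $(\g,\h)$ be a pair from Table \ref{tab:1}. Then $C$ acts on $M$ as a scalar if and only if $I$ appears in Table \ref{tab:2}.
\end{prop}

\subsection{Preliminaries}

The module $S^2\g=\C\kappa\oplus L(2\theta)\oplus Y$ is multiplicity-free. The summand $Y$ is irreducible in types $G_2$, $F_4$ and $E_6$, and otherwise
$$Y=\begin{cases}
L(\e_1+\e_2-\e_{N-1}-\e_N)\oplus\g & \mbox{if } \g=\sll_N,\\
S^2_0W\oplus\Lambda^4W & \mbox{if } \g=\so_N,\\
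L(2\e_1+2\e_2)\oplus L(\e_1+\e_2) & \mbox{if } \g=\spp_{2n}.
\end{cases}$$
As spaces of functions of $x\in\g$, the summands $S_0^2W$ and $L(\e_1+\e_2)$ are spanned by the entries of the traceless part of $x^2$, and $\Lambda^4W$ is spanned by the $4\times4$ Pfaffians.

Let $E$ be the sum of the non-trivial irreducible summands of $S^2\g$ in which $q$ has a non-zero component. Then $E$ is the submodule generated by $[\g,C]$, and $C\in E+\C\kappa$. Therefore
\begin{equation}\label{e:E}
\mbox{$C$ is a scalar on $M$ if and only if $E\subset I$.}
\end{equation}
Note that $E\ne0$, since $q$ is not a multiple of $\kappa$. By Lemma \ref{l:key} and Theorem \ref{t:pan},
\begin{equation}\label{e:van}
\mbox{$E$ vanishes on a non-zero nilpotent orbit exactly when it is in Table \ref{tab:1}.}
\end{equation}
In particular $E$ vanishes on $\Om$, so $E\subset Y$. As $I$ is the annihilator of some $L(\lambda)$, we can test \eqref{e:E} by means of Lemma \ref{l:zero}.

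\subsection{Proof of Proposition \ref{p:ann}}

For $\g=\so_N$, take an orthonormal basis of $W$, let $F_{ab}=e_{ab}-e_{ba}$ be the usual generators, and put
$$Q_{ab}=\frac12\sum_{c=1}^N(F_{ac}F_{cb}+F_{cb}F_{ac}).$$
Then $S^2_0W$ is spanned by the elements $Q_{ab}$ and $Q_{aa}-Q_{bb}$ with $a\ne b$.

\begin{lem}\label{l:so}
Let $(\g,\h)=(\so_N,\so_{N-1})$ with $N\ge5$. Then $E=S^2_0W$, and $E$ annihilates $L(\lambda)$ if and only if
\begin{equation}\label{e:so}
(x_i-x_{i+1})(x_i+x_{i+1}+\tfrac N2-i-1)=0\qquad(1\le i<\tfrac N2).
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\h$ annihilates the last basis vector. The Casimir elements of $\g$ and $\h$ then differ by a multiple of $Q_{NN}$, so $E=S_0^2W$.

Let $n=\lfloor N/2\rfloor$, and take the Cartan subalgebra spanned by the $F_{2i-1,2i}$. For $i\le n$ put $Q_i=\frac12(Q_{2i-1,2i-1}+Q_{2i,2i})$. If $N$ is odd, also put $Q_{n+1}=Q_{NN}$. The differences $Q_i-Q_{i+1}$ span $E_0$. Choose root vectors $e_\alpha,f_\alpha$ that are dual for the form $\frac12\operatorname{tr}(xy)$. For $i\le n$ we have
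$$2Q_i=-2F_{2i-1,2i}^2+\sum_{\alpha>0,\ (\alpha,\e_i)\ne0}(e_\alpha f_\alpha+f_\alpha e_\alpha).$$
The first term acts on $v^+$ as $2x_i^2$, and the term indexed by $\alpha$ acts as $(\lambda,\alpha)$. Hence $Q_i$ acts as
$$x_i^2+(\tfrac N2-i)x_i+\sum_{j<i}x_j.$$
If $N$ is odd, then $Q_{n+1}$ is the sum of $e_\alpha f_\alpha+f_\alpha e_\alpha$ over the positive short roots, and the same formula holds with $x_{n+1}=0$. Taking differences gives \eqref{e:so}.
\end{proof}

The weights in the next lemma are familiar from the theory of minimal representations in type $A$; compare \cite[Theorem 2.8]{Tam}.

\begin{lem}\label{l:sl}
In case {\rm (ii)}, $E$ annihilates $L(\lambda)$ if and only if $\lambda$ is as in Table \ref{tab:2}.
\end{lem}

\begin{proof}
Put $N=2n$. As $\g^\h=0$, we have $E=L(\e_1+\e_2-\e_{N-1}-\e_N)$. This is the kernel of the contraction $\Lambda^2W\otimes\Lambda^2W^*\to W\otimes W^*$, where the first space is the span of the $2\times2$ minors in $S^2\mathfrak{gl}_N$. The principal minor
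$$D_{ij}=e_{ii}e_{jj}-\tfrac12(e_{ij}e_{ji}+e_{ji}e_{ij})$$
contracts to $e_{ii}+e_{jj}$. So $E_0$ is spanned by the elements $D_{ik}+D_{jl}-D_{il}-D_{jk}$ with four distinct indices. For $i<j$, the element $D_{ij}$ acts on $v^+$ as $x_ix_j-\frac12(x_i-x_j)$. Hence $E_0v^+=0$ if and only if
$$(x_i-x_j)(x_k-x_l)=0=(x_j-x_k)(x_i-x_l+1)\qquad(i<j<k<l).$$
The listed weights satisfy these equations. Conversely, put $a_i=x_i-x_{i+1}$. By the first equation, $a_i=0$ apart from at most two adjacent indices. By the second, $x_1-x_N=-1$ if $a_j\ne0$ for some $j$ with $1<j<N-1$. These conditions leave only the listed weights.
\end{proof}

\begin{lem}\label{l:sp}
In case {\rm (iii)}, $E\subset I$ if and only if $I=J$.
\end{lem}

\begin{proof}
No summand of $Y$ has the form $L(k\theta)$, so $E\subset J$. Now suppose that $E\subset I=\Ann L(\lambda)$. The summand $L(\e_1+\e_2)$ vanishes on the orbit $(2^2,1^{2n-4})$, so \eqref{e:van} shows that $E$ contains $L(2\e_1+2\e_2)$.

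For $i<j$, let $\mathfrak s\cong\spp_4\cong\so_5$ be the subalgebra whose roots lie in the span of $\e_i$ and $\e_j$. The extremal vector of weight $2\e_i+2\e_j$ in $E$ is a $2\times2$ minor lying in $S^2\mathfrak s$, where it generates $S^2_0\C^5$. This space therefore annihilates the simple $\so_5$-module with highest weight $\frac12(x_i+x_j,x_i-x_j)$, and Lemma \ref{l:so} gives
$$x_j(x_i+\tfrac12)=0,\qquad x_i-x_j\in\{0,1\}\qquad(i<j).$$
If $x_2=\dots=x_n=0$, then $\lambda$ is $0$ or $\e_1$, contrary to $\dim M=\infty$. So $x_1=-\frac12$ and $x_n\in\{-\frac12,-\frac32\}$, and then $x_i=-\frac12$ for all $i<n$. These are the highest weights of the two oscillator modules, whose annihilator is $J$.
\end{proof}

\begin{lem}\label{l:g2}
In case {\rm (iv)} we have $E=\Lambda^4W$, and $E$ annihilates $L(\lambda)$ if and only if $\lambda$ is as in Table \ref{tab:2}.
\end{lem}

\begin{proof}
The summand $S^2_0W$ does not vanish on the orbit $(3,1^4)$, so $E=\Lambda^4W$ by \eqref{e:van}. The space $E_0$ is spanned by the Pfaffians of the subalgebras $\so_4$ with roots $\pm\e_i\pm\e_j$, where $i<j$. Up to a scalar, such a Pfaffian is the difference of the Casimir elements of the two factors $\sll_2$. It thus acts on $v^+$ as
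\begin{equation}\label{e:pf}
(x_i+x_j)(x_i+x_j+2)-(x_i-x_j)(x_i-x_j+2)=4x_j(x_i+1).
\end{equation}
These three expressions vanish precisely for the listed weights.
\end{proof}

\begin{lem}\label{l:jos}
In cases {\rm (v)--(x)} we have $E=Y$, and $E\subset I$ if and only if $I=J$.
\end{lem}

\begin{proof}
In cases (vii)--(x), $Y$ is irreducible. In case (v), its three summands are permuted transitively by $\Gamma$, which fixes $q$. In case (vi), $S^2_0W$ vanishes on the orbit $(2^4,1)$ and $\Lambda^4W$ vanishes on $(3,1^6)$, so $E$ equals neither of them, by \eqref{e:van}. Thus $E=Y$ in every case, and $Y\subset J$ as before.

If $Y\subset I$, then $\gr I$ contains $Y$ and $\kappa$, which generate the prime ideal of $\Ob_{\min}$. Since $\gr I$ vanishes on $\Om\subset\Ob$, it equals that ideal. Hence $I=J$.
\end{proof}

Proposition \ref{p:ann} follows from \eqref{e:E} and Lemmas \ref{l:so}--\ref{l:jos}.

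\section{The branching law}\label{s:branch}

\subsection{The main result}

Let $S_3$ denote the group $\Gamma$ of case (v), and let $\sigma\in S_3$ be the involution that centralizes $\so_7$.

\begin{prop}\label{p:branch}
Suppose that $(\g,\h,I)$ appears in Table \ref{tab:2}. Then $M|_\h$ is semisimple of finite length.
\begin{itemize}
\item[{\rm (a)}] If $M$ is not exceptional, then $\End_\h(M)$ is spanned by the $T_\gamma$ with $\gamma\in\Gamma_M$.
\item[{\rm (b)}] If $M$ is exceptional, then it embeds in a simple $\so_8$-module $\widetilde M$ annihilated by the Joseph ideal. Let $\Sigma$ be the stabilizer of $\widetilde M$ in $S_3$, and put $\Sigma_0=\Sigma\cap\langle\sigma\rangle$. Then $\End_\h(M)\cong e\,\C\Sigma\,e$ for a primitive idempotent $e$ of $\C\Sigma_0$.
\end{itemize}
\end{prop}

\subsection{Proof of Proposition \ref{p:branch}}

For non-exceptional $M$ we establish the following property.
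\begin{itemize}
\item[$(*)$] The map $U(\g)\to A$ factors through a $\Gamma$-equivariant homomorphism $U(\g)\to R$, where $R$ has countable dimension and $R^\Gamma$ is the image $B$ of $U(\h)$.
\end{itemize}
Given $(*)$, Lemma \ref{l:cliff} shows that $M|_\h$ is semisimple of finite length and that $\End_\h(M)$ is spanned by operators $T_\gamma$. Since every $T_\gamma$ with $\gamma\in\Gamma_M$ commutes with $\h$, this proves part (a).

\begin{lem}\label{l:b1}
In case {\rm (i)}, $(*)$ holds with $R=U(\g)/(E)$.
\end{lem}

\begin{proof}
Put $m_a=F_{aN}$ for $a<N$, so that $Q_{NN}=-\sum m_a^2$. For $a,b<N$, the following holds in $R$:
$$\delta_{ab}Q_{NN}=Q_{ab}\equiv-\tfrac12(m_am_b+m_bm_a)\pmod B.$$
Summing over $a=b$ gives $(N-2)Q_{NN}\in B$. As $[m_a,m_b]\in\h$, we deduce that $m_am_b\in B$ for all $a,b$. Also $\m B=B\m$, so $R=B+B\m$. The generator of $\Gamma$ fixes $B$ and negates $B\m$, whence $R^\Gamma=B$.
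\end{proof}

\begin{lem}\label{l:b2}
Property $(*)$ holds in cases {\rm (ii)} and {\rm (iii)}.
\end{lem}

\begin{proof}
In case (iii), take $R=A$. This is the even part of the Weyl algebra of $W=W_1\perp\dots\perp W_r$. Its $\Gamma$-invariants form the tensor product of the even parts of the Weyl algebras of the $W_i$, and this is $B$.

In case (ii), let $\mathcal D$ be the Weyl algebra on $X_i,\partial_i$ for $1\le i\le N=2n$, and map $e_{ij}$ to $X_i\partial_j+\frac12\delta_{ij}$. The generators span $W\oplus W^*\cong W\otimes\C^2$, so $\mathrm O_2(\C)$ acts on $\mathcal D$ and centralizes $\h$. By classical invariant theory \cite{Ho2}, $\mathcal D^{\mathrm O_2}$ is generated by $\h$, while $R=\mathcal D^{\mathrm{SO}_2}$ is generated by $\g$ and the central element $z=\sum X_i\partial_i$. The group $\mathrm O_2/\mathrm{SO}_2$ acts on $\g$ as $\Gamma$, and $R^\Gamma=B$.

It remains to show that $A$ is a quotient of $R$. Let $I=\Ann L(\lambda)$, where $\lambda$ is as in Table \ref{tab:2} with $s$ in position $k$. In the $\mathcal D$-module
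$$\C[\partial_1,\dots,\partial_{k-1}]\otimes X_k^s\,\C[X_k^{\pm1}]\otimes\C[X_{k+1},\dots,X_N],$$
the vector $v=1\otimes X_k^s\otimes1$ is killed by $X_i$ for $i<k$ and by $\partial_j$ for $j>k$. So it is a maximal vector of weight $\lambda$, and $zv=cv$ for a scalar $c$. Thus $L(\lambda)$ is a quotient of $Rv=U(\g)v$, and $I$ contains the kernel of the surjection $U(\g)\to R/(z-c)$.
\end{proof}

\begin{lem}\label{l:b3}
In cases {\rm (v)--(x)}, $(*)$ holds with $R=A$.
\end{lem}

\begin{proof}
Put $D=A^\Gamma$ and $d=\dim\OO$, and give $B\subset D$ the filtrations induced from $A$. Then
$$\C[\overline{\OO'}]\subset\gr B\subset\gr D=\C[\Ob]^\Gamma.$$
By Theorem \ref{t:pan} and Remark \ref{r:degree}, the last ring is finite over the first and has the same field of fractions. So the $k$-th filtered piece of $D/B$ has dimension $O(k^{d-1})$, while that of $B$ grows like $k^d$.

Write $D=u_1B+\dots+u_lB$. The map $B\to(D/B)^l$ given by $b\mapsto(bu_i+B)_i$ raises degrees by a bounded amount, so it is not injective. Hence $bD\subset B$ for some $b\ne0$. In the same way $Db'\subset B$ for some $b'\ne0$. Then $B$ contains the two-sided ideal $Db'bD$ of $D$, which is non-zero because $A$ is a domain. By Lemma \ref{l:simple}, $B=D$.
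\end{proof}

In case (iv), $\lambda+\rho$ is a permutation of $(t,\frac32,\frac12)$ for some $t\in\C$. The Casimir element $z$ of $\g$ acts by a scalar $z(t)$, which is a polynomial of degree one in $t^2$. Put $R=U(\so_7)/(E)$ and $R_t=R/(z-z(t))$, so that $A$ is a quotient of $R_t$. Let $\widetilde A=U(\so_8)/J$. The second assertion below extends a theorem of Levasseur and Smith \cite{LS} on the Joseph ideal of $\so_7$, for which $t=1$.

\begin{lem}\label{l:b4}
If $t^2=\frac14$, then the inclusion $\so_7\subset\so_8$ induces an isomorphism $R_t\cong\widetilde A^\sigma$. If $t^2\ne\frac14$, then $U(\h)\to R_t$ is surjective, so $(*)$ holds.
\end{lem}

\begin{proof}
The ring $\gr R$ is a quotient of $P=S(\g)/(E)$. This is the coordinate ring of the cone of bivectors $u\wedge v$, namely $\C[W\oplus W]^{\mathrm{SL}_2}$. In it, $\kappa$ is a multiple of the Gram determinant of $u$ and $v$, which is an irreducible polynomial. So $P/(\kappa)$ is a domain of dimension $10$.

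By Lemma \ref{l:jos}, $J$ contains $S^2_0\C^8$ and $\Lambda^4\C^8$, and the latter contains $E$. By \eqref{e:E} and Lemma \ref{l:b1}, applied to $(\so_8,\so_7)$, the element $z$ is a scalar in $\widetilde A$ and $R$ maps onto $\widetilde A^\sigma$. The weight $(-2,0,0,0)$ satisfies \eqref{e:so} and makes all the expressions \eqref{e:pf} vanish, so $J=\Ann L(-2\e_1)$ by Lemma \ref{l:jos}. This weight restricts to $(-2,0,0)$, for which $t=\frac12$. We thus have a surjection $R_{1/2}\to\widetilde A^\sigma$. Consider the maps
$$P/(\kappa)\twoheadrightarrow\gr R_{1/2}\to\gr\widetilde A.$$
The last ring has dimension $10$ and is finite over the first, by Theorem \ref{t:pan}. So the composite is injective, and $R_{1/2}\cong\widetilde A^\sigma$.

For the second assertion, fix an $\h$-isomorphism $\iota:W\to\m$. The $G_2$-invariants of three vectors $u,v,w\in W$ are generated by their inner products and an alternating trilinear form $\omega$ \cite{Sch}. An invariant that is linear in $w$ and fixed by $\mathrm{SL}_2$ has even total degree in $u$ and $v$. It is therefore $\omega(u,v,w)$ times a polynomial in the Gram determinant. In other words, $\Hom_\h(W,P)=\C[\kappa]\,\iota$.

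By Kostant's theorem \cite{Kos}, $\Hom_\h(W,U(\h))$ is free of rank one over the centre of $U(\h)$. It has a generator $\psi$ of degree $3$, the height of the highest short root. By the previous paragraph there are constants $a,b$ such that
$$\psi=(a+bz)\,\iota\quad\mbox{in }\Hom_\h(W,R).$$
These are not both zero. Indeed, $W=L(\e_1)$ is an $R$-module by Lemma \ref{l:g2}, and $U(\h)$ maps onto $\End(W)$, which contains $\m$. So $\psi$ acts non-trivially on $W$.

If $a+bz(t)\ne0$, then $\m$ lies in the image of $U(\h)$ in $R_t$, and that image is all of $R_t$. This fails for $t^2=\frac14$, since $S_3$ does not centralize $\m$. Hence $a+bz(t)$, a non-zero polynomial of degree at most one in $t^2$, vanishes at $t^2=\frac14$ and nowhere else.
\end{proof}

\begin{lem}\label{l:b5}
Proposition \ref{p:branch} is true for exceptional modules.
\end{lem}

\begin{proof}
By Lemma \ref{l:b4}, $M$ is a simple $\widetilde A^\sigma$-module. The module $\widetilde A\otimes_{\widetilde A^\sigma}M$ is cyclic, and it is non-zero because $\widetilde A^\sigma$ is a bimodule direct summand of $\widetilde A$. So it has a simple quotient $\widetilde M$, in which $M$ embeds.

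The images of $U(\g)$ and $U(\h)$ in $\widetilde A$ are $\widetilde A^\sigma$ and $\widetilde A^{S_3}$, the latter by Lemma \ref{l:b3}. Every subgroup of $S_3$ has trivial Schur multiplier, so $\widetilde M$ is a module for $\widetilde A\rtimes\Sigma$. It is faithful, by Lemma \ref{l:simple}. Lemma \ref{l:cliff} now shows that $\widetilde M$ is semisimple of finite length over both $\g$ and $\h$, with
$$\End_\g(\widetilde M)=\C\Sigma_0,\qquad\End_\h(\widetilde M)=\C\Sigma.$$
Hence $M=e\widetilde M$ for a primitive idempotent $e\in\C\Sigma_0$, and $\End_\h(M)=e\,\C\Sigma\,e$.
\end{proof}

All cases of Proposition \ref{p:branch} have now been covered.

\begin{proof}[Proof of Theorem \ref{t:2}]
If $M|_\h$ is simple, then $A^\h=\C$ by Schur's lemma. So $(\g,\h,I)$ appears in Table \ref{tab:2}, by Propositions \ref{p:orbit} and \ref{p:ann}. For such a triple, Proposition \ref{p:branch} shows that $M|_\h$ is simple if and only if $\End_\h(M)=\C$.

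Since $\g$ acts faithfully on $M$, the operator $T_\gamma$ is a scalar only when $\gamma=1$. This gives (a). In (b), $e\,\C\Sigma\,e$ is the endomorphism algebra of a representation of $\Sigma$ induced from a linear character of $\Sigma_0$. If $\Sigma\ne\Sigma_0$, this representation is either regular or a representation of $S_3$ of degree $3$, and so it is reducible. Thus $M|_\h$ is simple exactly when $\Sigma=\Sigma_0$.
\end{proof}

\section{Real and complex groups}\label{s:real}

Let $G$ be a connected simple Lie group with finite centre, which may now be complex. Let $H$ and $\pi$ be as in setting (R). The Harish-Chandra module $M$ of $\pi$ is a simple $\g$-module, and it has the same annihilator $I$ as the space of smooth vectors. Put $A=U(\g)/I$.

\begin{lem}\label{l:real}
The restriction $\pi|_H$ has the following properties.
\begin{itemize}
\item[{\rm (a)}] If $\pi|_H$ has finite length, then $A^H$ embeds in $\End_H(\pi)$, and $\dim A^\h<\infty$.
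\item[{\rm (b)}] Suppose that $\h$ is semisimple, $\dim A^\h<\infty$ and $A$ is a finitely generated left $U(\h)$-module. Then $\pi|_H$ has finite length. If $K$ is chosen as in Theorem \ref{t:3}, then $M|_\h$ is the Harish-Chandra module of $\pi|_{H^0}$, and $\End_{H^0}(\pi)=\End_\h(M)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) An element of $A^H$ acts on the smooth vectors by a closable operator, whose closure $T$ commutes with $\pi(H)$. The spectral projections of $T^*T$ lie in the finite-dimensional algebra $\End_H(\pi)$. So $T^*T$ has finite spectrum, $T$ is bounded, and $T\in\End_H(\pi)$. Since $H^0$ has finite index in $H$, the restriction $\pi|_{H^0}$ also has finite length, and the same argument applies to $A^{H^0}=A^\h$.

(b) Put $K'=K\cap H^0$. As $M$ is cyclic over $A$, it is a finitely generated $(\h,K')$-module. The centre of $U(\h)$ acts through the finite-dimensional algebra $A^\h$. By Harish-Chandra's theorems, such a module is admissible and has finite length \cite[Sections 3.4 and 4.2]{Wal}. Each $K'$-isotypic subspace of $M$ is finite-dimensional and dense in the corresponding subspace of $\pi$, so the two coincide. Thus $\pi|_{H^0}$ is an admissible unitary representation with Harish-Chandra module $M|_\h$, and the assertions follow.
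\end{proof}

In setting (R), Theorem \ref{t:1} is the combination of Lemma \ref{l:real} and Proposition \ref{p:orbit}.

\begin{proof}[Proof of Theorem \ref{t:3}]
If $\pi|_H$ is irreducible, then $(\g,\h)$ is in Table \ref{tab:1} by Theorem \ref{t:1}. The element $C$ is $H$-invariant, so it acts as a scalar by Lemma \ref{l:real}(a). Hence $I$ appears in Table \ref{tab:2}, by Proposition \ref{p:ann}.

Now let $I$ be any ideal in Table \ref{tab:2}. Then $A^\h\subset\End_\h(M)$ is finite-dimensional by Proposition \ref{p:branch}. So Proposition \ref{p:orbit} and Lemma \ref{l:real}(b) give $\End_{H^0}(\pi)=\End_\h(M)$. Both parts follow, since $\pi|_H$ is irreducible exactly when $\End_{H^0}(\pi)^H=\C$.
\end{proof}

Suppose next that $G$ is complex. Then $\g=\g_1\oplus\g_2$, where complex conjugation interchanges the two simple ideals. By Duflo's theorem, $A=A_1\otimes A_2$ with $A_i=U(\g_i)/I_i$ and $I_i$ primitive. Let $\OO_i$ be the orbit of $I_i$. If $\mathfrak k$ is the complexified Lie algebra of $K$, then $\g=\g_i+\mathfrak k$. So $M=A_iU(\mathfrak k)v$ for any non-zero $v\in M$, and therefore $\OO_i\ne0$.

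\begin{prop}\label{p:complex}
Let $G$ be complex. Then $\pi|_H$ has finite length if and only if $\h=\h_1\oplus\h_2$ with $\h_i\subset\g_i$, and both triples $(\g_i,\h_i,\OO_i)$ appear in Table \ref{tab:1}.

Suppose that this holds, that $H$ is connected and that $K$ is chosen as in Theorem \ref{t:3}. Then $\pi|_H$ is irreducible if and only if both $I_i$ appear in Table \ref{tab:2}, neither is the annihilator of an exceptional module, and $M$ has trivial stabilizer in $\Gamma_1\times\Gamma_2$.
\end{prop}

\begin{proof}
If $\pi|_H$ has finite length, then $\C[\Ob_1\times\Ob_2]^\h=\C$, as in the proof of Proposition \ref{p:orbit}. Hence $\g^\h=0$ and $(\g_1\otimes\g_2)^\h=0$. So $\h$ is semisimple, and none of its simple ideals projects non-trivially to both $\g_1$ and $\g_2$. Thus $\h=\h_1\oplus\h_2$, and each $\h_i$ is proper because conjugation interchanges them. The first assertion now follows from Proposition \ref{p:orbit} and Lemma \ref{l:real}.

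If $\pi|_H$ is irreducible, then the Casimir element of each $\h_i$ is a scalar, so each $I_i$ is in Table \ref{tab:2}. When neither ideal is exceptional, $(*)$ provides algebras $R_1$ and $R_2$. The criterion follows on applying Lemma \ref{l:cliff} to $R_1\otimes R_2$ and $\Gamma_1\times\Gamma_2$.

By unitarity, the Casimir eigenvalues of $\g_1$ and $\g_2$ are complex conjugates. So if one ideal is exceptional, then both are. In that case $M$ is a simple Harish-Chandra bimodule over the simple ring $\widetilde A^\sigma$. Its infinitesimal character $(\frac32,\frac12,\frac12)$ is the one attached to the even orbit $(4,2)$ of $\spp_6$, whose dual is $(3,1^4)$. By \cite[Theorem III]{BV}, these bimodules are parametrized by the characters of a quotient of the component group of $(3,1^4)$, so there are at most two.

The eigenspaces $\widetilde A^\pm$ of $\sigma$ are two such bimodules. To see that $\widetilde A^-$ is simple, note that a non-zero sub-bimodule $V$ satisfies $\widetilde A^-V=\widetilde A^+$, whence $\widetilde A^-=\widetilde A^-\widetilde A^-V\subset V$. The two are not isomorphic, as only $\widetilde A^+$ has non-zero $\so_7$-invariants. Finally, $S_3$ acts faithfully on the domain $\gr\widetilde A$, so all its irreducible representations occur in $\widetilde A$. The fixed points of the subgroup of order $3$ therefore form a non-zero proper $U(G_2)$-sub-bimodule of each of $\widetilde A^\pm$. Hence $\pi|_H$ is reducible.
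\end{proof}

\section{$p$-adic groups}\label{s:padic}

It remains to prove Theorem \ref{t:1} in setting (P). Characters of small compact subgroups now take the place of the annihilator, following the method of Howe \cite{Ho1}.

\subsection{Preliminaries}

Write $\g_F=\h_F\oplus\m_F$ for the orthogonal decomposition of the Lie algebra of $G$, and $\varphi$ for the projection to $\h_F$. Fix a non-trivial additive character $\psi$ of $F$ and a lattice $L=L_\h\oplus L_\m$. Let $L^*=L_\h^*\oplus L_\m^*$ be the dual lattice for $\psi\circ\kappa$. For large $n$, the sets $G_n=\exp(p^nL)$ and $H_n=\exp(p^nL_\h)$ are compact open subgroups of $G$ and $H$.

For large $n$ and $n\le m\le\frac32n$, the Campbell--Hausdorff formula shows that $\exp$ induces an isomorphism $p^nL/p^mL\to G_n/G_m$. The characters of this group are
$$\chi_X(\exp Z)=\psi(\kappa(X,Z)),\qquad X\in p^{-m}L^*/p^{-n}L^*,$$
and $\chi_X$ restricts to $\chi_{\varphi(X)}$ on $H_n$.

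By \cite{HC}, the character of $\pi$, pulled back by $\exp$, agrees near $0$ with a finite sum $\sum c_\Omega\widehat\mu_\Omega$. Here $\Omega$ runs over the nilpotent $G$-orbits in $\g_F$, and $\mu_\Omega$ is an invariant measure on $\Omega$. The \emph{wave front set} $\mathcal W$ is the closure of the union of the orbits with $c_\Omega\ne0$. Like each nilpotent orbit, it is stable under multiplication by $p^{\pm2}$. For $n$ large and $X$ as above, the multiplicity of $\chi_X$ in $\pi|_{G_n}$ is
$$\sum_\Omega c_\Omega\,\mu_\Omega(X+p^{-n}L^*).$$
In particular $\mathcal W\ne\{0\}$, as $\dim\pi^{G_n}$ is unbounded. We also obtain the following.
\begin{itemize}
\item[(A)] If $\chi_X$ occurs in $\pi|_{G_n}$, then $X+p^{-n}L^*$ meets $\mathcal W$.
\item[(B)] If $X+p^{-n}L^*$ meets exactly one orbit with $c_\Omega\ne0$, then $\chi_X$ occurs in $\pi|_{G_n}$.
\end{itemize}
The same statements hold for each irreducible representation of $H$.

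\subsection{Proof of Theorem \ref{t:1}}

\begin{lem}\label{l:p1}
If $\pi|_H$ has finite length, then $(\g,\h,\OO)$ appears in Table \ref{tab:1} for each orbit $\OO$ of $\pi$.
\end{lem}

\begin{proof}
The module $\pi|_H$ is finitely generated. An open subgroup of $C_G(H)$ fixes a finite generating set, and so acts trivially. If $\g^\h\ne0$, then $\ker\pi$ is a closed normal subgroup of positive dimension, hence open. This is impossible, as $\pi$ is admissible and infinite-dimensional. So $\g^\h=0$ and $\h$ is semisimple.

Let $\Omega$ be maximal in the closure order among the orbits with $c_\Omega\ne0$, and take $X\in\Omega$. For large $k$, the set $X+p^kL^*$ meets no other such orbit. Fix such a $k$, let $j$ be large and put $n=2j-k$. By (B), the character $\chi_{p^{-2j}X}$ of $G_n$ occurs in $\pi$. Its restriction to $H_n$ occurs in one of the finitely many composition factors of $\pi|_H$. By (A) for that factor, $\varphi(X)+p^kL_\h^*$ contains a nilpotent element. Letting $k\to\infty$, we see that $\varphi(X)$ is nilpotent.

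Thus $q$ vanishes on $\Omega$. As $\Omega$ is Zariski dense in the orbit of $\g$ that contains it, $q$ vanishes on every orbit of $\pi$. Now apply Lemma \ref{l:key} and Theorem \ref{t:pan}.
\end{proof}

\begin{lem}\label{l:p2}
If $(\g,\h,\OO)$ appears in Table \ref{tab:1} for each orbit $\OO$ of $\pi$, then $\pi|_H$ has finite length.
\end{lem}

\begin{proof}
By Theorem \ref{t:pan}, $\mathcal W\cap\m_F=0$ and $\varphi(\mathcal W)$ consists of nilpotent elements. By compactness and homogeneity there is an integer $a\ge0$ such that, for all $k\in\Z$,
\begin{equation}\label{e:proper}
X\in\mathcal W,\ \varphi(X)\in p^{-k}L^*\quad\Longrightarrow\quad X\in p^{-k-a}L^*.
\end{equation}

We first claim that
\begin{equation}\label{e:adm}
\pi^{H_k}\subset\pi^{G_{k+a}}\quad\mbox{for all large $k$.}
\end{equation}
Otherwise, take $v\in\pi^{H_k}$ that is fixed by $G_m$ but not by $G_{m-1}$, where $m>k+a$. Put $n=m-a-1\ge k$, and write $v$ as a sum of eigenvectors for distinct characters $\chi_X$ of $G_n/G_m$. Each of these is trivial on $H_n$, and by (A) we may take $X\in\mathcal W$. Then $\varphi(X)\in p^{-n}L^*$, so $X\in p^{1-m}L^*$ by \eqref{e:proper}. Thus $G_{m-1}$ fixes $v$, a contradiction. In particular, each $\pi^{H_k}$ is finite-dimensional.

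The nilpotent elements of $L_\h^*$ form a compact set. By the Jacobson--Morozov theorem, each is $H$-conjugate to an element of $pL_\h^*$. So there is a finite set $S\subset H$ with the following property: for every $k$ and every nilpotent $Y\in p^{-k}L_\h^*$, some $s\in S$ satisfies $\Ad(s)Y\in p^{1-k}L_\h^*$. Choose $b\ge1$ such that $\Ad(s)^{-1}L_\h\subset p^{1-b}L_\h$ for all $s\in S$.

Let $k$ be large and let $\tau$ be a subquotient of $\pi|_H$ with $\tau^{H_k}\ne0$. Take an eigenvector $v\in\tau^{H_k}$ for $H_{k-b}$. Its character also occurs in $\pi^{H_k}$. By \eqref{e:adm} and (A), it is the restriction of a character $\chi_X$ of $G_{k-b}$ with $X\in\mathcal W$. So $Y=\varphi(X)$ is a nilpotent element of $p^{-k}L_\h^*$. Choose $s\in S$ for this $Y$. For $Z\in p^{k-1}L_\h$ we have
$$\tau(\exp Z)\tau(s)v=\tau(s)\tau(\exp\Ad(s)^{-1}Z)v=\psi(\kappa(\Ad(s)Y,Z))\,\tau(s)v=\tau(s)v.$$
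Hence $\tau^{H_{k-1}}\ne0$. The bound on $k$ needed here does not depend on $\tau$. So there is a $k_0$ such that every non-zero subquotient of $\pi|_H$ has a non-zero $H_{k_0}$-fixed vector. The length of $\pi|_H$ is therefore at most $\dim\pi^{H_{k_0}}$.
\end{proof}

Lemmas \ref{l:p1} and \ref{l:p2} establish Theorem \ref{t:1} in setting (P), and with this all three theorems are proved.

\end{document}
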